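\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pr}{\mathrm{pr}}

\newtheorem{ithm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Chern numbers of generalized complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

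\begin{document}

\begin{abstract}
We find a topological obstruction to the integrability of generalized almost
complex structures in all dimensions. Such a structure on a closed
$2n$-manifold determines two almost complex structures $J_\pm$, whose
orientations differ by a sign $\eps$. We prove that integrability forces
\[
\bigl(c_1(J_+)+c_1(J_-)\bigr)\bigl(c_{n-1}(J_+)-\eps\,c_{n-1}(J_-)\bigr)=0,
\]
however singular the type change may be. Hence in every even dimension at least
six there are generalized almost complex structures, of either parity, which are
not homotopic to integrable ones. The proof rests on a version of Bott's
vanishing theorem for Lie algebroids whose anchor has non-constant rank.
Finally, we show that integrability imposes no other linear relation on Chern
numbers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}\label{s:intro}

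This paper asks whether the integrability of a generalized complex (GC)
structure can be detected by characteristic classes. We first recall the
necessary language and state three theorems. The remaining sections contain the
proofs.

\subsection{Background on GC geometry}\label{ss:background}
GC structures are due to Hitchin \cite{Hi} and Gualtieri, and \cite{Gu} is our
reference for the facts in this subsection. Let $M$ be a connected smooth
manifold of dimension $2n$. A \emph{generalized almost complex structure} on $M$
is an automorphism $\cJ$ of $TM\oplus T^*M$, with $\cJ^2=-1$, that is orthogonal
for the natural pairing of signature $(2n,2n)$. Let $L$ be its $+i$-eigenbundle
and $\rho:L\to T_\bC M$ the projection. The structure is \emph{integrable}, or a
\emph{GC structure}, if the sections of $L$ are closed under the Courant
bracket. We allow the bracket to be twisted by any closed real $3$-form. In the
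integrable case $L$ is a complex Lie algebroid with anchor $\rho$.

The \emph{type} of $\cJ$ at $x\in M$ is $\dim_\bC\ker\rho_x$. It is $0$ for a
symplectic structure and $n$ for a complex structure. A GC structure is
\emph{regular} if its type is constant.

Up to homotopy, a generalized almost complex structure is the same as a pair
$(J_+,J_-)$ of almost complex structures on $M$; see Section \ref{s:linalg}.
Complex structures have $J_-=J_+$, and symplectic structures have $J_-=-J_+$. We
orient $M$ by $J_+$ and write
\[
c_k^\pm=c_k(TM,J_\pm).
\]
The \emph{sign} of $\cJ$ is $\eps=1$ if $J_+$ and $J_-$ induce the same
orientation, and $\eps=-1$ otherwise. It records the parity of the type $k$,
since $\eps=(-1)^{n-k}$. Without any integrability, $J_+$ and $J_-$ have the same
Pontryagin classes, and
\begin{equation}\label{e:euler}
c_n^+-\eps\,c_n^-=0,
\end{equation}
because both terms equal the Euler class.

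The local consequences of integrability are well understood. Abouzaid and
Boyarchenko \cite{AB} showed that a GC manifold is a Poisson manifold, and that
near any point it is the product of a symplectic factor and a factor whose
Poisson tensor vanishes at that point. They also showed that the second factor
is described to first order by a complex Lie algebra. Bailey \cite{Ba1} proved
that this factor comes from a holomorphic Poisson structure.

The global consequences are much less clear. A regular GC structure has a
transversely holomorphic foliation, to which Bott's vanishing theorem \cite{Bo}
applies, and further obstructions for a prescribed foliation are given in
\cite{Ba2}. But these obstructions concern structures of constant type, and type
change is known to produce many new examples, such as those of \cite{CG1}; see
\cite{CW} for recent work in dimension four. As far as we know, no homotopy class
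of generalized almost complex structures in dimension greater than four has been
shown to contain no integrable structure.

\subsection{The obstruction}\label{ss:obstruction}
For a generalized almost complex structure $\cJ$ on a closed $2n$-manifold $M$,
define
\[
\Theta(\cJ)=\bigl\langle (c_1^++c_1^-)\,(c_{n-1}^+-\eps\,c_{n-1}^-),[M]\bigr\rangle\in\bZ .
\]
This number depends only on the homotopy class of $\cJ$. Our main result is the
following.

\begin{ithm}\label{t:main}
If $\cJ$ is integrable, with respect to any twisting $3$-form, then
$\Theta(\cJ)=0$.
\end{ithm}

Nothing is assumed about the locus where the type changes. For $n=2$ and
$\eps=1$ the statement is equivalent to \eqref{e:euler}. For $n=2$ and $\eps=-1$
the type is constantly $1$, and the statement is Bott's theorem. For $n\geq3$ it
is a new constraint, for both signs.

\begin{cor}\label{c:fail}
Let $n\geq 3$ and $\eps=\pm1$. The manifold $\bC\bP^3\times(S^2)^{n-3}$ carries
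infinitely many homotopy classes of generalized almost complex structures of
sign $\eps$ that contain no integrable structure.
\end{cor}

On $\bC\bP^3$ itself, every pair of even classes occurs as $(c_1^+,c_1^-)$ for
each sign, whereas integrability forces $c_1^+=\pm c_1^-$ (see
\S\ref{ss:examples}). There is also a consequence for bihermitian geometry.

\begin{cor}\label{c:gk}
The two complex structures of a compact generalized K\"ahler manifold of
dimension $2n$ have the same Chern number $c_1c_{n-1}$.
\end{cor}

The number $\Theta$ vanishes when $J_-=\pm J_+$. Thus Theorem \ref{t:main}
obstructs homotopy classes, and it does not produce an almost complex manifold
with no GC structure at all. In particular it says nothing about the existence
problems for complex or symplectic structures. Theorem \ref{t:main} and its
corollaries are proved in Section \ref{s:main}.

\subsection{A vanishing theorem for Lie algebroids}\label{ss:vanishing}
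If a GC structure is regular of type $k$, Bott's theorem gives
$(c_1^++c_1^-)^{k+1}=0$. One might expect this to hold whenever the type is at
most $k$, but that is false: Remark \ref{r:naive} gives a closed $6$-manifold of
type at most $2$ with $(c_1^++c_1^-)^3\neq0$. The reason is that the Lie algebra
$\ker\rho_x$, which is the one found in \cite{AB} when the type at $x$ is $n$,
can act nontrivially on the canonical line. A correct extension of Bott's theorem
has to take $\ker\rho$ into account.

Let $L$ be any complex Lie algebroid over $M$, with anchor $\rho:L\to T_\bC M$.
Write $C^\bullet(L)=\Gamma(\bigwedge^\bullet L^*)$, with differential $d_L$ and
cohomology $H^\bullet_L(M)$. The anchor induces a ring homomorphism
$\rho^*:H^\bullet(M;\bC)\to H^\bullet_L(M)$. Let $L^\times$ be the complement of
the zero section in the total space of $L$, and put
\[
Z=\{v\in L^\times:\rho(v)=0\}.
\]
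This is a closed subset of $L^\times$, which may be very singular.

\begin{ithm}\label{t:vanish}
Let $M$ be a closed oriented manifold of dimension $m$, and let $L$ be a complex
Lie algebroid of rank $r\geq1$ over $M$. Suppose that $\gamma\in
H^\bullet(M;\bC)$ pulls back to zero on a neighborhood of $Z$ in $L^\times$. If
$a_1,\dots,a_k\in\ker\rho^*$ and $k>m-r$, then
\[
a_1\cdots a_k\cdot\gamma=0 .
\]
\end{ithm}

When $\rho$ is injective we may take $\gamma=1$, and the statement becomes the
degree count behind Bott's theorem. For a GC structure $r=m$, so a single factor
$a_1$ is enough. Theorem \ref{t:vanish} is proved in Section \ref{s:vanish}. The
proof uses neither a stratification nor a local normal form.

\subsection{Uniqueness of the obstruction}\label{ss:unique}
Our last result says that Theorem \ref{t:main} is the complete answer at the
level of linear relations among Chern numbers.

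\begin{ithm}\label{t:unique}
Fix $n\geq1$ and $\eps=\pm1$. Let $P$ be a rational polynomial of degree $n$ in
the classes $c_k^\pm$, where $\deg c_k^\pm=k$. Suppose that $\langle
P,[M]\rangle=0$ for every closed untwisted GC manifold $M$ of dimension $2n$ and
sign $\eps$. Then, modulo the equality of the Pontryagin classes of $J_+$ and
$J_-$, the polynomial $P$ is a linear combination of
\[
c_n^+-\eps\,c_n^-\qquad\text{and}\qquad
(c_1^++c_1^-)(c_{n-1}^+-\eps\,c_{n-1}^-).
\]
\end{ithm}

The proof is in Section \ref{s:unique}. Products of complex and symplectic
manifolds do not suffice for it, and we also need a family of type-changing
structures on projective bundles over a nilmanifold.

\subsection{Credits}
Theorem \ref{t:vanish} descends from Bott's theorem \cite{Bo}. Singular
holomorphic foliations were treated by Baum and Bott \cite{BB}, and arguments of
this kind were applied to holomorphic Poisson structures by Polishchuk \cite{Po}
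and by Gualtieri and Pym \cite{GP}. Our proof uses a smooth enlargement of the
Weil algebra of a Lie algebroid \cite{Me,AC}. The device of inverting the
differential of an odd element is taken from equivariant localization
\cite{BGV}. The flat connection on $\det L$ is that of Evens, Lu and Weinstein
\cite{ELW}. The number $c_1c_{n-1}$ is familiar from the work of Libgober and
Wood \cite{LW}. Section \ref{s:unique} follows Milnor's method of detecting
generators by power sums, and for $j=3$ the manifolds $Z_j$ constructed there
are stable GC manifolds in the sense of Cavalcanti and Gualtieri \cite{CG2}.

\section{Linear algebra}\label{s:linalg}

\subsection{}
Let $\cJ$ be a generalized almost complex structure. Choose a $\cJ$-invariant
maximal positive definite subbundle $C_+\subset TM\oplus T^*M$; the space of
choices is contractible. Let $C_-$ be its orthogonal complement. The projection
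to $TM$, which we also call $\rho$, is an isomorphism on each of $C_\pm$, and it
carries $\cJ$ to almost complex structures $J_\pm$. The bundles $C_\pm$ are the
graphs of $b\pm g$ for a $2$-form $b$ and a Riemannian metric $g$, and both
$J_\pm$ are $g$-orthogonal. Conversely, any two almost complex structures can be
deformed to be orthogonal for one metric $g$, and they then define a structure
$\cJ$ on the sum of the graphs of $\pm g$.

The map $v\mapsto\re v$ is a complex linear isomorphism from $L$ to $(TM\oplus
T^*M,\cJ)$. Hence
\begin{equation}\label{e:c1L}
c_1(L)=c_1^++c_1^- .
\end{equation}

\subsection{}
The next lemma explains the second factor of $\Theta$. It does not require
integrability.

\begin{lem}\label{l:delta}
The class $\delta=c_{n-1}^+-\eps\,c_{n-1}^-$ pulls back to zero on a
neighborhood of $Z$ in $L^\times$.
\end{lem}

\begin{proof}
For $v\in L$ write $\re v=e_++e_-$ with $e_\pm\in C_\pm$, and set
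$u=\rho(e_+)$. Thus $u$ is a section of the pullback of $TM$ to $L$. Consider the
open set
\[
O=\{v\in L:\ g(J_+u,J_-u)>0\}\subset L^\times .
\]

Suppose that $v\in Z$. Then $\re v$ and $\cJ\re v=\re(iv)$ both have zero
projection to $TM$. The first fact gives $\rho(e_-)=-u$, so $u\neq0$. The second
then gives $J_+u=J_-u$. Therefore $Z\subset O$.

On $O$ the vectors $w_t=(1-t)J_+u+tJ_-u$, for $0\le t\le1$, are nonzero and
orthogonal to $u$. Orient the quotient bundle $Q_t=TM/\langle u,w_t\rangle$ using
the orientation of $M$ and the frame $(u,w_t)$. Its Euler class does not depend
on $t$. Now $Q_0$ is the quotient of $(TM,J_+)$ by a trivial complex line, with
its complex orientation, so $e(Q_0)=c_{n-1}^+$. Similarly $Q_1$ is the quotient
of $(TM,J_-)$ by a trivial complex line, with $\eps$ times its complex
orientation, so $e(Q_1)=\eps\,c_{n-1}^-$.
\end{proof}

\section{The vanishing theorem}\label{s:vanish}

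\subsection{Strategy of the proof}
In this section $M$, $L$ and $\gamma$ are as in Theorem \ref{t:vanish}. We may
multiply $\gamma$ by any class without affecting the hypothesis. By Poincar\'e
duality it is therefore enough to show that
\begin{equation}\label{e:goal}
\int_M\alpha_1\wedge\cdots\wedge\alpha_k\wedge\gamma=0,
\end{equation}
where the $\alpha_i$ are closed forms representing the $a_i$, the letter $\gamma$
also denotes a representative closed form, and the integrand has degree $m$.

The proof has four steps.
\begin{enumerate}[(1)]
\item We embed the de Rham complex of $M$ in a differential algebra $(\cA,D)$
defined on the total space of $L$.
\item We equip $\cA$ with a filtration $\cF^\bullet$ and an integral. Each
$\alpha_i$ is cohomologous to an element of $\cF^1$, and the integral vanishes on
$\cF^k$.
\item We show that $\gamma$ has a primitive in $\cF^0$ away from the zero
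section. It is then cohomologous to a compactly supported element $U\in\cF^0$.
\item We compute the integral of $\alpha_1\cdots\alpha_kU$ in two ways.
\end{enumerate}

\subsection{Step 1}
Let $\pr:L\to M$ be the projection. Let $\cV\subset T^*_\bC L$ be the annihilator
of the vertical vectors of type $(1,0)$. For an open subset $O$ of the total space
of $L$, define
\[
\cA(O)=\Gamma\bigl(O,\textstyle\bigwedge(\cV\oplus\pr^*L^*)\bigr).
\]
This algebra is $\bZ/2$-graded by exterior degree. A section $\lambda$ of $L^*$
gives two elements of $\cA$: an odd element, still written $\lambda$, and the
fibrewise linear function $\hat\lambda$, which is even. Let $x^i$ be local
coordinates on $M$, let $\theta^a$ be a local frame of $L^*$, and put
$v^a=\hat\theta^a$. Then $\cA$ is locally the exterior algebra on
\[
dx^i,\qquad d\bar v^a,\qquad\theta^a
\]
over the ring of smooth complex functions of $(x,v)$. Let $\cB\subset\cA(L)$ be the
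subalgebra generated by $\Omega^\bullet(M;\bC)$ and $C^\bullet(L)$. Let $\cW$ be
the subalgebra generated by $\cB$ and the functions $\hat\lambda$; it is the Weil
algebra of $L$.

Fix a connection $\nabla$ on $L^*$. With summation over repeated indices, define
\[
E^i=dx^i-\rho^*dx^i=dx^i-\rho^i_a\theta^a,\qquad
q(\lambda)=d_L\lambda+E^i\,\nabla_{\dd/\dd x^i}\lambda .
\]
The element $q(\lambda)\in\cB$ is globally defined and has exterior degree $2$.
For $f\in C^\infty(M)$ we have $df=d_Lf+E^i\,\dd f/\dd x^i$, so that
\begin{equation}\label{e:q}
q(f\lambda)=f\,q(\lambda)+df\cdot\lambda .
\end{equation}
Hence there is a unique odd derivation $D:\cB\to\cW$ which is the de Rham
differential on forms on $M$ and satisfies
\[
D\lambda=\hat\lambda+q(\lambda).
\]
Extend it to $\cW$ by setting
\[
D\hat\lambda=-Dq(\lambda).
\]
This is consistent: applying $D$ to \eqref{e:q} gives
$D(f\hat\lambda)=df\cdot\hat\lambda+f\,D\hat\lambda$. The same identity shows that
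there is an algebra homomorphism
\[
\jmath:\Omega^\bullet(O;\bC)\longrightarrow\cA(O)
\]
which is the identity on functions and on sections of $\cV$, and which sends the
ordinary $1$-form $d\hat\lambda$ to $D\hat\lambda$. Finally, extend $D$ to all of
$\cA(O)$ by putting $D\xi=\jmath(d\xi)$ for sections $\xi$ of $\bigwedge\cV$.

In local terms, with $q^a=q(\theta^a)$, the odd derivation $D$ is given by
\begin{equation}\label{e:D}
\begin{gathered}
Df=\frac{\dd f}{\dd x^i}\,dx^i+\frac{\dd f}{\dd v^a}\,Dv^a
+\frac{\dd f}{\dd\bar v^a}\,d\bar v^a,\qquad D(dx^i)=D(d\bar v^a)=0,\\
D\theta^a=v^a+q^a,\qquad Dv^a=-Dq^a .
\end{gathered}
\end{equation}

\begin{lem}\label{l:D2}
We have $D\circ\jmath=\jmath\circ d$ and $D^2=0$.
\end{lem}

\begin{proof}
The derivation $D^2$ vanishes on forms on $M$, and $D^2\theta^a=Dv^a+Dq^a=0$. So
$D^2$ vanishes on $\cB$, and therefore $D^2v^a=-D^2q^a=0$. It follows that
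$D\circ\jmath=\jmath\circ d$ holds on $dv^a$. It holds on the other generators of
$\Omega^\bullet(O;\bC)$ by definition. Consequently $D^2$ vanishes on the image of
$\jmath$, which together with the $\theta^a$ generates $\cA$ locally.
\end{proof}

\subsection{Step 2}
From now on $O$ is invariant under the action of the unit circle on $L$ by scalar
multiplication. A function $f$ on $O$ has \emph{weight} $w\in\bZ$ if
$f(x,e^{it}v)=e^{iwt}f(x,v)$. The elements $E^i,\theta^a,d\bar v^a$ form another
local system of exterior generators of $\cA$. We assign them the weights
\[
\operatorname{wt}E^i=1,\qquad\operatorname{wt}\theta^a=0,\qquad
\operatorname{wt}d\bar v^a=-1 .
\]
Let $\cF^p\subset\cA(O)$ consist of the elements which, locally on $M$, are finite
sums of monomials $fE^I\theta^Jd\bar v^K$ of total weight at least $p$. Note that
$dx^i=E^i+\rho^i_a\theta^a$ lies in $\cF^0$.

Under a change of coordinates and frame, the $E^i$ transform linearly among
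themselves, and so do the $\theta^a$. The $d\bar v^a$ transform linearly up to
multiples of $\bar v^b\,dx^i$, which lie in $\cF^{-1}$. So $\cF^p$ is well
defined. Clearly $\cF^p\cF^{p'}\subset\cF^{p+p'}$.

The following lemma is the only place where we use the identity $d_L^2=0$.

\begin{lem}\label{l:filt}
\begin{enumerate}[(a)]
\item $D\cF^p\subset\cF^p$.
\item The map $\jmath$ sends circle-invariant forms into $\cF^0$.
\item If $\alpha$ is a form on $M$ and $\rho^*\alpha=d_L\mu$ with $\mu\in
C^\bullet(L)$, then $\alpha-D\mu\in\cF^1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varpi:\cW\to C^\bullet(L)$ be the algebra homomorphism which is $\rho^*$ on
forms on $M$, is the identity on $C^\bullet(L)$, and kills every $\hat\lambda$. Its
kernel is locally generated by the $E^i$ and the $v^a$, so it lies in $\cF^1$.

We have $\varpi D=d_L\varpi$ on $\cB$. Indeed, this holds on forms on $M$ because
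$\rho^*$ is a chain map, and on $\theta^a$ because $\varpi(q^a)=d_L\theta^a$. This
proves (c). It also gives
\[
\varpi(DE^i)=d_L\varpi(E^i)=0,\qquad
\varpi(Dv^a)=-d_L\varpi(q^a)=-d_L^2\theta^a=0 .
\]
Thus $DE^i$ and $Dv^a$ lie in $\cF^1$, while $D\theta^a\in\cF^0$. If $f$ has weight
$w$, then $\dd f/\dd v^a$ has weight $w-1$ and $\dd f/\dd\bar v^a$ has weight
$w+1$. So $Df\in\cF^w$ by \eqref{e:D}, and (a) follows.

An invariant form is locally a sum of terms $f\,dx^Idv^Jd\bar v^K$ in which $f$ has
weight $|K|-|J|$. Since $\jmath(dv^a)=Dv^a\in\cF^1$, we obtain (b).
\end{proof}

The component of top exterior degree of an element $\xi\in\cA(L)$ has the local
form
\[
f\,dx^1\cdots dx^m\;\theta^1\cdots\theta^r\;d\bar v^1\cdots d\bar v^r .
\]
Replacing each $\theta^a$ by $dv^a$ turns it into a form of top degree on $L$,
which does not depend on the coordinates or the frame. If $\xi$ has compact
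support, we define $\int\xi$ to be the integral of this form.

\begin{lem}\label{l:int}
Let $\xi\in\cA(L)$ have compact support.
\begin{enumerate}[(a)]
\item $\int D\xi=0$.
\item If $\xi\in\cF^p$ and $p>m-r$, then $\int\xi=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Using a partition of unity on $M$, we may work in one chart and one frame.

(a) The elements $q^a$ are even, nilpotent and independent of $v$. So
\[
T=\exp\Bigl(-q^a\frac{\dd}{\dd v^a}\Bigr)
\]
is a finite sum and defines an algebra automorphism, namely the substitution
$v^a\mapsto v^a-q^a$. Since $T-1$ is a sum of derivatives in the $v^a$, the map $T$
preserves the integral. Put
\[
D_0=dx^i\frac{\dd}{\dd x^i}+d\bar v^a\frac{\dd}{\dd\bar v^a}
+v^a\frac{\dd}{\dd\theta^a}.
\]
We claim that $TD=D_0T$. This holds on $\cB$, because $TD\theta^a=v^a$. Hence
$TDv^a=-D_0q^a=D_0Tv^a$. The claim for an arbitrary function follows from the chain
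rule, and it is trivial on $d\bar v^a$.

Therefore $\int D\xi=\int D_0T\xi$. The first two terms of $D_0$ produce total
derivatives. The third lowers the degree in $\theta$, so it contributes nothing to
the top component.

(b) The top monomial equals $E^1\cdots E^m\theta^1\cdots\theta^rd\bar v^1\cdots
d\bar v^r$, which has weight $m-r$. So its coefficient in $\xi$ is a sum of
functions of positive weight. Each of them integrates to zero over every fibre of
$L$.
\end{proof}

\subsection{Step 3}
Choose Hermitian metrics on $L$ and $T_\bC M$, linear in the first argument. Write
$\langle\theta,v\rangle$ and $\langle E,\rho(v)\rangle$ for the odd elements
obtained by inserting the vectors $(\theta^a)$ and $(E^i)$ in that argument. Define
\[
\vartheta=\frac{\langle\theta,v\rangle}{|v|^2}\quad\text{on }L^\times,\qquad\qquad
\kappa=-\frac{\langle E,\rho(v)\rangle}{|\rho(v)|^2}\quad\text{on }L^\times\setminus Z .
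\]
Modulo terms of positive exterior degree, $D\theta^a$ equals $v^a$ and $DE^i$ equals
$-\rho^i_av^a$. So $D\vartheta$ and $D\kappa$ are both of the form
$1+\text{nilpotent}$. They are thus invertible, and the elements
\[
\eta_0=\vartheta\,(D\vartheta)^{-1},\qquad\eta=\kappa\,(D\kappa)^{-1}
\]
satisfy $D\eta_0=1$ and $D\eta=1$ on their domains.

The difference between them is that $\vartheta$ has weight $-1$, while $\kappa$ has
weight $0$. By Lemma \ref{l:filt}(a) and the finite geometric series for
$(D\kappa)^{-1}$, we have $\eta\in\cF^0$.

\begin{lem}\label{l:primitive}
There is an element $\beta\in\cF^0\subset\cA(L^\times)$ with $D\beta=\gamma$.
\end{lem}

\begin{proof}
By hypothesis $\pr^*\gamma=d\beta_1$ on a neighborhood $O$ of $Z$. The set $Z$ is
circle-invariant. After shrinking $O$ and averaging, we may assume that $O$ and
$\beta_1$ are invariant. Let $\psi$ be an invariant smooth function on $L^\times$,
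supported in $O$ and equal to $1$ near $Z$.

By Lemmas \ref{l:D2} and \ref{l:filt}, the element
\[
\gamma'=\gamma-D\bigl(\psi\,\jmath(\beta_1)\bigr)
\]
is closed, lies in $\cF^0$, and vanishes near $Z$. So $\eta\gamma'$ extends by zero
to $L^\times$, lies in $\cF^0$, and satisfies $D(\eta\gamma')=\gamma'$. Take
$\beta=\psi\,\jmath(\beta_1)+\eta\gamma'$.
\end{proof}

Let $\chi$ be a smooth function of $|v|^2$ which vanishes near the zero section and
equals $1$ outside a compact set. Then
\[
U=\gamma-D(\chi\beta)
\]
is a closed element of $\cF^0\subset\cA(L)$ with compact support.

\subsection{Step 4}
Put $\alpha=\alpha_1\cdots\alpha_k$. Choose $\mu_i\in C^\bullet(L)$ with
$\rho^*\alpha_i=d_L\mu_i$, and set $\alpha_i'=\alpha_i-D\mu_i$. By Lemma
\ref{l:filt}(c) we have $\alpha_1'\cdots\alpha_k'U\in\cF^k$. Since $U$ is closed and
compactly supported, the two parts of Lemma \ref{l:int} give
\begin{equation}\label{e:first}
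\int\alpha\,U=\int\alpha_1'\cdots\alpha_k'\,U=0 .
\end{equation}

We now compute the same integral using the other primitive $\eta_0\gamma$ of
$\gamma$. Set
\[
U_0=\gamma-D(\chi\eta_0\gamma)=(1-\chi-D\chi\cdot\eta_0)\,\gamma .
\]
The element $\zeta=\beta-\eta_0\gamma$ is closed on $L^\times$, so
$\zeta=D(\eta_0\zeta)$. Hence
\[
U-U_0=-D(\chi\zeta)=D(D\chi\cdot\eta_0\,\zeta).
\]
The element $D\chi\cdot\eta_0\zeta$ has compact support in $L^\times$. Therefore
\begin{equation}\label{e:second}
\int\alpha\,U=\int\alpha\,U_0=-\int\alpha\,\gamma\cdot D\chi\cdot\eta_0 ,
\end{equation}
the term containing $1-\chi$ having no top component.

Since $\alpha\gamma$ has degree $m$, we only need $D\chi\cdot\eta_0$ modulo the
$dx^i$. Work in a unitary frame. Define the \emph{excess} of a monomial to be the
number of factors $\theta^a$ minus the number of factors $d\bar v^a$. The top
monomial has excess $0$. Modulo the $dx^i$, the element $q^a$ has excess $2$, and
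all terms of $Dv^a$ have excess at least $1$. Writing $\db=d\bar v^a\,\dd/\dd\bar
v^a$, we conclude that
\[
D\chi\cdot\eta_0\equiv\db\chi\cdot\vartheta\,(1+\db\vartheta)^{-1}
\]
modulo the $dx^i$ and terms of positive excess.

Replacing $\theta^a$ by $dv^a$ turns $\vartheta$ into $\dd\log|v|^2$. So the
integral of $D\chi\cdot\eta_0$ over a fibre is, up to a sign depending only on $r$,
the Bochner--Martinelli integral
\[
\int_{\bC^r}\db\chi\wedge\dd\log|v|^2\wedge\bigl(\db\dd\log|v|^2\bigr)^{r-1}
=(2\pi i)^r .
\]
Thus \eqref{e:second} equals $\pm(2\pi i)^r\int_M\alpha\wedge\gamma$. Comparing with
\eqref{e:first} proves \eqref{e:goal}, and with it Theorem \ref{t:vanish}.\qed

\section{The obstruction to integrability}\label{s:main}

\subsection{Proof of Theorem \ref{t:main}}
Let $\cJ$ be integrable. Then $L$ is a complex Lie algebroid of rank $2n=\dim M$.
As in \cite{ELW}, the line bundle $\det L\otimes\det T^*_\bC M$ carries a flat
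$L$-connection, given by
\[
\nabla^L_e(X\otimes\nu)=[e,X]\otimes\nu+X\otimes\mathcal L_{\rho(e)}\nu .
\]
Choose an ordinary connection $\nabla$ on the same line bundle, with curvature $F$.
The difference $\nabla^L_e-\nabla_{\rho(e)}$ defines a section $\mu$ of $L^*$, and
flatness of $\nabla^L$ reads $\rho^*F+d_L\mu=0$. Since $\det T^*_\bC M$ is trivial,
it follows from \eqref{e:c1L} that
\[
\rho^*(c_1^++c_1^-)=0\quad\text{in }H^2_L(M).
\]
By Lemma \ref{l:delta} we may apply Theorem \ref{t:vanish} with $k=1$,
$a_1=c_1^++c_1^-$ and $\gamma=\delta$. This gives $\Theta(\cJ)=0$.\qed

\begin{rem}
The same proof shows that $a\cdot\delta=0$ for every $a\in H^2(M;\bC)$ with
$\rho^*a=0$. For instance, $a$ may be the first Chern class of any generalized
holomorphic vector bundle.
\end{rem}

\subsection{Proof of Corollary \ref{c:fail}}\label{ss:examples}
On a closed oriented $6$-manifold, every integral lift of $w_2$ is the first Chern
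class of an almost complex structure inducing the given orientation \cite{Wa}. Let
$h$ be the positive generator of $H^2(\bC\bP^3;\bZ)$. For any integers $k,l$ and
either sign $\eps$, we thus obtain a generalized almost complex structure
$\cJ_{k,l}$ of sign $\eps$ on $\bC\bP^3$ with
\[
c_1^+=2kh,\qquad c_1^-=2lh,
\]
and with $J_+$ inducing the standard orientation. From $c_1^2-2c_2=p_1=4h^2$ we get
$c_2^+=2(k^2-1)h^2$ and $c_2^-=2(l^2-1)h^2$. Hence
\[
\Theta(\cJ_{k,l})=4(k+l)\bigl(k^2-1-\eps(l^2-1)\bigr).
\]
For $\eps=1$ this vanishes only if $k=\pm l$. For $\eps=-1$ it vanishes only if
$k=-l$ or $k=l=\pm1$.

Now take the product with $n-3$ copies of the complex structure on $S^2$. By
\eqref{e:euler}, the class $\delta$ of the product is the product of the class
$\delta$ of $\bC\bP^3$ with the Euler class of $(S^2)^{n-3}$. So $\Theta$ is
multiplied by $2^{n-3}$. It therefore takes infinitely many nonzero values, and
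Theorem \ref{t:main} applies.\qed

\subsection{Proof of Corollary \ref{c:gk}}
A generalized K\"ahler structure with complex structures $J_\pm$ consists of two GC
structures, whose associated pairs are $(J_+,J_-)$ and $(J_+,-J_-)$. If the first
has sign $\eps$, the second has sign $(-1)^n\eps$. Theorem \ref{t:main} gives
\[
(c_1^++c_1^-)(c_{n-1}^+-\eps\,c_{n-1}^-)=0,\qquad
(c_1^+-c_1^-)(c_{n-1}^++\eps\,c_{n-1}^-)=0 .
\]
Adding these, we find $c_1^+c_{n-1}^+=\eps\,c_1^-c_{n-1}^-$. This is the assertion,
since $J_-$ induces the orientation $\eps[M]$.\qed

\section{Uniqueness of the obstruction}\label{s:unique}

All GC structures in this section are untwisted.

\subsection{The ring of Chern numbers}
Let $t_j(V)$ denote the $j$-th power sum of the Chern roots of a complex vector
bundle $V$. The even power sums are polynomials in the Pontryagin classes, so we
can write
\[
t_j(TM,J_\pm)=x_j\pm y_j\quad(j\text{ odd}),\qquad
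t_j(TM,J_\pm)=s_j\quad(j\text{ even}).
\]
Let $R$ be the graded polynomial ring over $\bQ$ on the symbols $x_j,y_j$ ($j$ odd)
and $s_j$ ($j$ even), each of degree $j$. Newton's formulas define elements
$c_k^\pm\in R$. The polynomials $P$ of Theorem \ref{t:unique}, taken modulo the
equality of Pontryagin classes, are exactly the elements of $R_n$.

Declaring the generators primitive makes $R$ a Hopf algebra. Its graded dual $S$ is
a commutative algebra. A closed generalized almost complex $2n$-manifold $M$ defines
an element $[M]\in S_n$ by evaluation, and $[M\times M']=[M][M']$. We will use the
following standard fact \cite{MM}: a family of homogeneous elements of $S$ is a
system of polynomial generators if its restrictions to the span of the
$x_j,y_j,s_j$ form a basis of the graded dual of that span.

The involution $y_j\mapsto-y_j$ exchanges $c_k^+$ and $c_k^-$. Let $R^\pm$ and
$S^\pm$ be its eigenspaces. Let $G^\eps\subset S$ be the span of the classes of
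closed GC manifolds of sign $\eps$. Then $G^\eps G^{\eps'}\subset G^{\eps\eps'}$.

A complex manifold has sign $1$, and its class lies in $S^+$ because all $y_j$
vanish. A symplectic $2j$-manifold has sign $(-1)^j$, and its class lies in
$S^{(-1)^j}$ because all $x_i$ vanish. The complex manifolds $\bC\bP^j$, together
with the symplectic manifolds $\bC\bP^j$ for odd $j$, generate $S$. Consequently
$S^\eps\subset G^\eps$. It follows that
\[
I=(G^-\cap S^+)\oplus(G^+\cap S^-)
\]
is an ideal of $S$. If $M$ is a GC manifold of sign $\eps$, then the component of
$[M]$ in $S^{-\eps}$ belongs to $I$. We denote this component by $[M]'$.

We will bound the size of $S/I$ by exhibiting two families of GC manifolds.

\subsection{Two families of examples}
We describe the examples by pure spinors \cite{Gu}. A line bundle of complex pure
spinors $\varphi\in\bigwedge^\bullet T^*_\bC M$ defines a generalized almost complex
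structure if the Mukai pairing of $\varphi$ with $\bar\varphi$ is nowhere zero. The
structure is integrable if locally $d\varphi=e\cdot\varphi$ for some section $e$ of
$T_\bC M\oplus T_\bC^*M$, acting by Clifford multiplication. We take $\bar L$ to be
the annihilator of $\varphi$. Then a holomorphic volume form gives $J_\pm$ equal to
the complex structure, and $e^{-i\omega}$ gives $J_+=-J_-$ compatible with $\omega$.

Both families involve the following computation. Let $N$ be a complex line bundle
over a closed oriented $4$-manifold $Y$. Put $\nu=c_1(N)$ and
$d=\langle\nu^2,[Y]\rangle$. For $j\geq3$, the projective bundle
$\bP(N\oplus\cO^{j-2})$ has dimension $2j$. Stably, its vertical tangent bundle $V$
has Chern roots $h+\nu,h,\dots,h$, where $h$ occurs $j-2$ times and
$h^{j-2}(h+\nu)=0$. So $h^{j-2}\nu^2$, $h^{j-1}\nu$ and $h^j$ evaluate to $d$, $-d$
and $d$. This gives
\begin{equation}\label{e:tj}
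t_j(V)=(h+\nu)^j+(j-2)h^j\ \longmapsto\ \tfrac12(j+1)(j-2)\,d .
\end{equation}
For $j=4$ we also need
\begin{equation}\label{e:t2}
t_2(V)^2=(3h^2+2h\nu+\nu^2)^2\ \longmapsto\ 7d .
\end{equation}

\begin{lem}\label{l:B}
For each $j\geq2$ there is a closed GC manifold $B_j$ of dimension $2j$ and sign
$(-1)^{j-1}$ such that
\[
(TB_j,J_+)\cong F\oplus N',\qquad(TB_j,J_-)\cong\bar F\oplus N'.
\]
Here $F$ has rank $j-1$ and $t_j(F)\neq0$, and $N'$ is a line bundle with
$c_1(N')^2=0$.
\end{lem}

\begin{proof}
Let $f:B\to C$ be a holomorphic submersion from a compact K\"ahler manifold
$(B,\omega)$ of complex dimension $j$ onto a curve. If $z$ is a local coordinate on
$C$, the closed pure spinors $f^*dz\wedge e^{-i\omega}$ define a GC structure. It is
pointwise the sum of the symplectic structure on $F=\ker df$ and the complex
structure on $N'=f^*TC$. It remains to arrange that $t_j(F)\neq0$.

For $j=2$, take a Kodaira fibration of nonzero signature \cite{Ko,At}. Then $t_2(F)$
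evaluates to three times the signature. For $j\geq3$, take
$\bP(\cO(1,1)\oplus\cO^{j-2})$ over $\bC\bP^1\times\bC\bP^1$, projected to the first
factor, and apply \eqref{e:tj} with $d=2$.
\end{proof}

\begin{lem}\label{l:Z}
There are a closed oriented $4$-manifold $Y$ and a line bundle $N$ on $Y$ with
$d\neq0$ such that, for every $j\geq3$, the manifold $Z_j=\bP(N\oplus\cO^{j-2})$ has
a GC structure of sign $-1$ for which both $(TZ_j,J_\pm)$ are isomorphic to
$V\oplus\cO^2$.
\end{lem}

\begin{proof}
Let $Y$ be a compact nilmanifold with an invariant coframe $e^1,\dots,e^4$ satisfying
\[
de^1=de^2=0,\qquad de^3=e^1e^2,\qquad de^4=e^1e^3 .
\]
The form $e^1e^4+e^2e^3$ is closed and has nonzero square. Its class is a real
multiple of a rational class \cite{No}. So there is a principal circle bundle $P\to
Y$ with a connection form $\tau$ such that $d\tau=c(e^1e^4+e^2e^3)$ for some
$c\neq0$. Put
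\[
\psi=e^1+ie^2,\qquad\beta=c(e^2e^4-ie^3e^4).
\]
A direct computation gives $d\beta=d\tau\wedge\psi$. Hence
\[
\Sigma=\tau\wedge\psi-\beta
\]
is a closed complex $2$-form on $P$.

Let the circle act on $X=\bC\bP^{j-2}$ by rotating one homogeneous coordinate, with
generating vector field $\xi$. The quotient of $P\times X$ by the diagonal action is
$Z_j$, where $N$ is a line bundle associated with $P$. We have $d\neq0$.

For a local holomorphic volume form $\Omega$ on $X$, the form
$\Omega^h=\Omega-\tau\wedge\iota_\xi\Omega$ on $P\times X$ is horizontal for the
diagonal action. So are the forms
\[
\varphi_t=e^{-\beta}\wedge\bigl(t\,\iota_\xi\Omega+\psi\wedge\Omega^h\bigr),
\qquad0\le t\le1 .
\]
They depend linearly on the value of $\Omega$ at each point, so for each $t$ they
span an invariant line bundle, which descends to $Z_j$.

Each $\varphi_t$ is pure, since it is obtained from the decomposable form
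$\psi\wedge\Omega^h$ by the exponential of a bivector followed by $e^{-\beta}$. In
the Mukai pairing of $\varphi_t$ with $\bar\varphi_t$, the terms containing
$\iota_\xi\Omega$ or its conjugate do not have full degree along $X$. So the pairing
is a nonzero multiple of
\[
\im\beta\wedge\psi\wedge\bar\psi\wedge\Omega^h\wedge\bar\Omega^h,
\]
which is nowhere zero. Thus $\varphi_t$ is a path of generalized almost complex
structures.

Up to the real $2$-form $\re\beta$, the structure $\varphi_0$ is the sum of a
symplectic structure on the trivial plane bundle $\ker\psi$, the complex structure
on a trivial line defined by $\psi$, and the complex structure on $V$. This
determines the sign and the bundles $(TZ_j,J_\pm)$.

Finally we check that $\varphi_1$ is integrable. We have
\[
\varphi_1=e^\Sigma\wedge\varphi',\qquad\varphi'=\iota_\xi\Omega+\psi\wedge\Omega .
\]
Trivialize $Z_j$ by a local section of $P$. Then $\Sigma$ becomes a closed $2$-form
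$b$ on an open subset of $Y$. Write $d\iota_\xi\Omega=f\Omega$, and let $w$ be a
complex vector field on $Y$ with $\psi(w)=1$. Then
$d\varphi'=f\Omega=\iota_{fw}\varphi'$, and so
$d\varphi_1=(fw-\iota_{fw}b)\cdot\varphi_1$.
\end{proof}

\begin{rem}\label{r:naive}
The $6$-manifold $Z_3$ has sign $-1$, so its type is even and at most $2$. However,
$c_1^\pm=2h+\nu$, and $(2h+\nu)^3$ evaluates to $2d\neq0$. This is the example
announced in \S\ref{ss:vanishing}.
\end{rem}

\subsection{Proof of Theorem \ref{t:unique}}
We first show that
\begin{equation}\label{e:bound}
\dim\,(S/I)_n\le\min(n+1,4).
\end{equation}

All $y_i$ vanish on $Z_j$, so $[Z_j]\in G^-\cap S^+\subset I$. For odd $j$, this
class is nonzero on $x_j$ by \eqref{e:tj}. The class $[B_j]'\in I$ is the component
of $[B_j]$ in $S^{(-1)^j}$. By Lemma \ref{l:B}, it is nonzero on $s_j$ when $j$ is
even. When $j$ is odd, it is nonzero on $y_j$ and zero on $x_j$. Therefore the
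classes
\begin{equation}\label{e:gens}
[B_j]'\quad(j\geq2),\qquad[Z_j]\quad(j\geq3\text{ odd}),
\end{equation}
together with a basis of $S_1$, are polynomial generators of $S$. Let $I'\subset I$
be the ideal generated by the classes \eqref{e:gens}. Then $S/I'$ is a polynomial
ring on two generators of degree $1$. To obtain \eqref{e:bound}, it suffices to show
that the element $[Z_4]\in I$, which has degree $4$, does not lie in $I'$.

Consider
\[
\Gamma=\sum_{j\geq0}\Gamma_j
=\exp\Bigl(\sum_{j\text{ odd}}\frac{y_j}{j}-\sum_{j\text{ even}}\frac{s_j}{j}\Bigr),
\qquad\Gamma_j\in R_j\cap R^{(-1)^j}.
\]
As the exponential of a primitive element, $\Gamma$ defines a ring homomorphism
$S\to\bQ$. On $B_j$ it equals the total Chern class of $F$. Since $F$ has rank $j-1$,
the class $\Gamma_j$ vanishes on $B_j$, and so $\Gamma$ kills $[B_j]'$. For odd $j$
every monomial of $\Gamma_j$ contains some $y_i$, so $\Gamma$ kills $[Z_j]$. Thus
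$\Gamma$ vanishes on $I'$. On the other hand, \eqref{e:tj} and \eqref{e:t2} give
\[
\Gamma\bigl([Z_4]\bigr)=\Bigl\langle\frac{s_2^2}{8}-\frac{s_4}{4},[Z_4]\Bigr\rangle
=\pm\Bigl(\frac78-\frac54\Bigr)d\neq0 .
\]
This proves \eqref{e:bound}.

Next, for $\eps=\pm1$ define
\[
e_\eps=c_n^+-\eps\,c_n^-,\qquad f_\eps=x_1(c_{n-1}^+-\eps\,c_{n-1}^-).
\]
Both lie in $R_n\cap R^{-\eps}$, so they annihilate $S^\eps$. They annihilate
$G^\eps$ by \eqref{e:euler} and Theorem \ref{t:main}. Hence all four of these
elements annihilate $I$.

We claim that they span a space of dimension $\min(n+1,4)$. For $n=1$ they span
$R_1$. For $n=2$ they span the space generated by $x_1y_1$, $x_1^2$ and $y_1^2-s_2$.
For $n\geq3$, the element $f_\eps$ is nonzero and divisible by $x_1$, while $e_\eps$
is not divisible by $x_1$. Indeed, $c_n^+$ contains the monomials $x_n$ and $y_n$ if
$n$ is odd, and the monomials $s_n$ and $y_1x_{n-1}$ if $n$ is even. The claim
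follows. By \eqref{e:bound}, the four elements span the whole annihilator of $I$ in
$R_n$.

Finally, suppose that $P\in R_n$ annihilates $G^\eps$. Since $S^\eps\subset G^\eps$,
we have $P\in R^{-\eps}$. Both summands of $I$ are contained in $G^\eps$, so $P$
annihilates $I$. Therefore $P$ is a linear combination of $e_\eps$ and $f_\eps$. As
$c_1^++c_1^-=2x_1$, this proves Theorem \ref{t:unique}.\qed

\end{document}
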